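\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsthm, amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bS{\mathbf{S}}
\def\cE{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the Dunfield--Thurston conjecture that random groups fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\langle a,b \mid R\rangle$, where $R$ is a random word of length $n$. We say that $G$ \emph{fibres} if it maps onto $\Z$ with a finitely generated free kernel. Dunfield and Thurston (2006) conjectured that $G$ fibres with probability tending to one if $R$ is chosen from the commutator subgroup. We prove this conjecture, extend it to all random groups of deficiency one, and find the proportion of fibrations among the epimorphisms $G\to\Z$. For an unrestricted relator, the probability of fibring was known to lie between $0.0006$ and $0.975$, and experiments suggested the value $0.94$. We show that it lies between $0.87$ and $0.93$ for all large $n$.
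\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a uniformly random cyclically reduced word of length $n$ in the letters $a^{\pm1},b^{\pm1}$, and consider the group $G:=\langle a,b\mid R\rangle$. An epimorphism $G\to\Z$ is a \emph{fibration} if its kernel is a finitely generated free group, and $G$ \emph{fibres} if it has a fibration. We study the probabilities
$$p_n:=\P\{G \mbox{ fibres}\}, \qquad p_n^0:=\P\{G \mbox{ fibres}\mid R \mbox{ lies in the commutator subgroup}\}$$
as $n\to\infty$. Whenever we condition on the commutator subgroup, $n$ is even.

The problem is due to Dunfield and Thurston~\cite{DT}. They showed that a random tunnel number one $3$-manifold, whose fundamental group also has two generators and one relator, fibres over the circle with probability tending to zero. This holds both for one and for two boundary tori. For random groups they proved that $0.0006\le p_n\le 0.975$ for large $n$, and reported that experimentally $p_n$ tends to about $0.94$. The same bounds and the same figure are recorded in the recent survey~\cite{LNB}. Two boundary tori correspond to a relator in the commutator subgroup, and for this case Dunfield and Thurston conjectured in \cite[Sec.~1]{DT} that $p_n^0\to1$.

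Later work concerns more generators. Sapir and \v{S}pakulov\'a~\cite{SS} embedded almost all one-relator groups with at least three generators into ascending HNN extensions of free groups. Kielak, Kropholler and Wilkes~\cite{KKW} proved that a random group with $k$ generators and $k-1$ relators fibres with probability bounded away from zero. Kudlinska~\cite{Kud} showed that this probability is also bounded away from one.

Our first result proves the conjecture, for any number of generators.

\begin{theo}\label{FIBRES}
Fix $k\ge2$ and $1\le d\le k-1$. Let $R_1,\dots,R_{k-1}$ be independent uniformly random cyclically reduced words of length $n$ in $a_1^{\pm1},\dots,a_k^{\pm1}$, the first $d$ of which are conditioned to lie in the commutator subgroup. Then the group
$$\langle a_1,\dots,a_k\mid R_1,\dots,R_{k-1}\rangle$$
fibres with probability tending to one. In particular, $p_n^0\to1$.
\end{theo}

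By \cite{Kud}, the statement is false for $d=0$.

For two generators we can say how many fibrations there are. Let $S_i\in\Z^2$ be the vector of exponent sums of the first $i$ letters of $R$, and identify a vector $\phi$ with the linear form $z\mapsto\phi\cdot z$. For $R$ in the commutator subgroup, let $\Phi(R)$ be the set of unit vectors $\phi$ such that the sequence $\phi(S_1),\dots,\phi(S_n)$ attains its minimum exactly once and its maximum exactly once. This set is a finite union of arcs. By a theorem of Brown~\cite{Brown}, a primitive integer vector off the coordinate axes defines a fibration if and only if its direction lies in $\Phi(R)$. Hence the normalized length $|\Phi(R)|$ is the asymptotic proportion of fibrations among all epimorphisms $G\to\Z$, ordered by the Euclidean norm.

\begin{theo}\label{DENSITY}
Let $R$ be conditioned to lie in the commutator subgroup. For every arc $I$ of the unit circle,
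$$|\Phi(R)\cap I|\longrightarrow\int_I\rho(\phi)^2\,d\phi \quad\mbox{in probability},$$
where $d\phi$ is the normalized length and $\rho$ is the function given by \eqref{rho} below.
\end{theo}

The same function governs unrestricted relators.

\begin{theo}\label{BOUNDS}
We have $0.934<\rho(\phi)<0.96435$ for almost every $\phi$, and
$$0.87<p_n<0.93$$
for all sufficiently large $n$.
\end{theo}

Thus $p_n$ does not tend to $0.94$. The proof uses no computer, and all the arithmetic is displayed. Theorems~\ref{DENSITY} and~\ref{BOUNDS} together give a quantitative form of the conjecture.

\begin{cor*}
If $R$ is conditioned to lie in the commutator subgroup, then with probability tending to one, between $87\%$ and $93\%$ of the epimorphisms $G\to\Z$ are fibrations.
\end{cor*}

In \cite{DT} the length of the relator is bounded rather than fixed. Our results on $G$ carry over to that model, for reduced and for cyclically reduced words, by conditioning on the length of the cyclic reduction.

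The main step of the proof shows that the shapes of a random relator near its extreme points in several directions are asymptotically independent. The idea of using many extreme points of a Brownian bridge appears in \cite{SS} and \cite{KKW}. For fibring one has to control opposite extreme points simultaneously, and for Theorems~\ref{DENSITY} and~\ref{BOUNDS} one needs their exact law. We obtain it by cutting the path at its minima and reversing a part of it, as in the classical fluctuation theory of random walks (Feller~\cite[Ch.~XII]{Feller}). The cyclic argument of Sparre Andersen and Spitzer~\cite{Spitzer} then expresses the main term of $\rho$ through the Ihara zeta function of the square lattice.

In Section~\ref{Sec Walks} we explain the heuristics and translate the problem into the language of random walks. In Section~\ref{Sec Minimum} we find the limit law of the path near its minima. Theorems~\ref{FIBRES} and~\ref{DENSITY} are proved in Section~\ref{Sec Fibring}. The two bounds of Theorem~\ref{BOUNDS} are proved in Sections~\ref{Sec Upper} and~\ref{Sec Lower}, and Section~\ref{Sec Concluding} lists what remains open.

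\section{From words to walks}\label{Sec Walks}

\subsection{Heuristics for the probability of fibring}
A reduced word traces a lattice path that never retraces its last step. Fibring in a direction $\phi$ requires the lowest and the highest points of this path to be visited only once. A second visit to the lowest point means that a loop is attached there. Long loops are unlikely, since they have to stay in a half-plane. So a single visit is a local event, which has some probability $\rho(\phi)\in(0,1)$, and the two extremes together give $\rho(\phi)^2$.

If the path is not closed, only one pair of directions $\pm\phi$ is available. If it is closed, all directions are available. Different directions have their extreme points far apart, so they provide as many independent trials as we wish.

\subsection{Definitions and standard facts}
Fix $k\ge2$, and put $q:=2k-1$ and $\sigma^2:=1/(k-1)$. Identify the letters $a_i^{\pm1}$ with the elements of $\cE:=\{\pm e_1,\dots,\pm e_k\}\subset\Z^k$. By a \emph{path} we always mean a lattice path with steps in $\cE$ in which no step $e$ is followed by $-e$. A path of length $\ell$ has \emph{weight} $q^{-\ell}$, and the weight of a set of paths is the sum of their weights. We write $c,C$ for positive constants that depend only on $k$.

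Let $X_1$ be uniform on $\cE$, let $X_{i+1}$ be uniform on $\cE\setminus\{-X_i\}$ given the past, and put $S_i:=X_1+\dots+X_i$. Then $X_1\cdots X_n$ is a uniform reduced word, and the probability of a path is $q/(2k)$ times its weight. The word is cyclically reduced if $X_n\ne-X_1$, and it lies in the commutator subgroup if $S_n=0$. Write $\P_e:=\P\{\,\cdot\mid X_1=e\}$. Since $\E(X_{i+1}\mid X_i)=X_i/q$, the sequence
$$Y_i:=S_i+X_i/(q-1),\qquad i\ge1,$$
is a martingale with bounded increments.

Let $\bS_n(t):=S_{nt}/(\sigma\sqrt n)$ for $t\in[0,1]$, with linear interpolation. We use two standard limit theorems for walks driven by a finite Markov chain. By the invariance principle, under each $\P_e$ the process $\bS_n$ converges weakly to a standard Brownian motion $B$ in $\R^k$. By the local limit theorem (see \cite{KS}, and \cite{Sharp} for free groups),
\begin{equation}\label{LLT}
\P_e\{S_n=z,\,X_n=f\}=\frac{1}{k(\sigma^2n)^{k/2}}\Bigl(g\Bigl(\frac{z}{\sigma\sqrt n}\Bigr)+o(1)\Bigr)
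\end{equation}
uniformly in $e,f\in\cE$ and in $z\in\Z^k$ with $z_1+\dots+z_k\equiv n\pmod 2$. Here $g$ is the standard Gaussian density. Parity is the only lattice obstruction, because every step may be repeated.

For a unit vector $\phi$, the theorem of Durrett, Iglehart and Miller~\cite{DIM} gives the weak convergence
\begin{equation}\label{meander}
\delta^{-1}\,\P\Bigl\{B\in\cdot\,,\ \min_{0\le t\le1}\phi(B(t))>-\delta\Bigr\}\longrightarrow\mu_\phi\qquad\mbox{as }\delta\searrow0.
\end{equation}
The measure $\mu_\phi$ is $\sqrt{2/\pi}$ times the law of a Brownian meander in the direction $\phi$ plus an independent Brownian motion orthogonal to $\phi$.

We need two facts from group theory. In both, $\psi:\Z^k\to\Z$ is an epimorphism that vanishes on the exponent sum vectors of the relators and does not vanish on any $e_i$. The relators are nonempty and cyclically reduced, and their paths are read cyclically.
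\begin{enumerate}
\item[(F1)] (Brown~\cite[Sec.~4]{Brown}; see also \cite[Secs.~4 and 5]{DT}.) Let $k=2$. The map $\langle a,b\mid R\rangle\to\Z$ induced by $\psi$ is a fibration if and only if the sequence $\psi(S_1),\dots,\psi(S_n)$ attains its minimum exactly once and its maximum exactly once.
\item[(F2)] (Kielak, Kropholler and Wilkes~\cite[Theorems 2.8, 2.9 and 3.4]{KKW}.) Let $R_1,\dots,R_{k-1}$ satisfy the small cancellation condition $C''(1/6)$, that is, $C'(1/6)$ with no proper powers. Suppose that for every $i$, the minimum and the maximum of $\psi$ along $R_i$ are each attained exactly once, at a vertex whose two edges are labelled by $a_i^{\pm1}$ and $a_k^{\pm1}$. Then $\psi$ induces a fibration of $\langle a_1,\dots,a_k\mid R_1,\dots,R_{k-1}\rangle$.
\end{enumerate}

These criteria motivate the following definition. If the minimum of $\psi(S_0),\dots,\psi(S_n)$ is attained at a single time $j$, and $0<j<n$, then the \emph{$\psi$-mark} of the path is the unordered pair $\{-X_j,X_{j+1}\}$. Otherwise the $\psi$-mark is the symbol $*$.

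Call a unit vector $\phi$ \emph{generic} if its coordinates are linearly independent over $\Q$. For such a vector, put
$$H:=\{z\in\Z^k:\phi(z)>0\},\qquad \cE_+:=\cE\cap H.$$
A \emph{strand} is a path that starts at $0$ and then stays in $H$. A \emph{loop} is a path of positive length from $0$ to $0$ whose other vertices lie in $H$. For $e,f\in\cE_+$, let $L_{ef}$ be the weight of the loops whose second vertex is $e$ and whose penultimate vertex is $f$. Reversing a loop shows that the matrix $L$ is symmetric. Let $J_{ef}:=1$ for $e\ne f$ and $J_{ee}:=0$, and put
$$N:=J+JLJ+JLJLJ+\cdots.$$
Thus $N_{ef}$ is the weight of the sequences of loops, possibly empty, that can be inserted between the steps $-e$ and $f$ without backtracking. Finally, put
$$\tau_\phi:=\min\{i\ge1:\phi(S_i)\le0\},\qquad v_e:=\E_e\bigl(\phi(Y_1)-\phi(Y_{\tau_\phi})\bigr),\quad e\in\cE_+.$$
We have $v_e>0$ because $\phi(Y_1)>0>\phi(Y_{\tau_\phi})$ under $\P_e$. The finiteness of $\tau_\phi$ and $N$ is shown in Lemma~\ref{STRANDS}.

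\section{Strands and loops at a minimum}\label{Sec Minimum}

We begin with estimates for paths that stay in a half-space. For a fixed direction, the asymptotics of the survival probability is a special case of the results of Grama, Lauvergnat and Le Page~\cite{GLL}. We need a functional statement in which the direction varies, so we give a proof.

\begin{lem}\label{STRANDS}
(a) For all unit vectors $\psi$ and all $j\ge1$, the paths of length $j$ from $0$ along which $\psi\ge0$ have weight at most $Cj^{-1/2}$.

(b) Those of them that end at a point where $\psi=0$ have weight at most $Cj^{-4/3}$. In particular, $N$ is finite.

(c) Let $\phi$ be generic and $e\in\cE_+$. As $j\to\infty$ and $\psi\to\phi$,
$$\sqrt j\;\P_e\{\bS_j\in\cdot\,,\ \tau_\psi>j\}\longrightarrow\sigma^{-1}v_e\,\mu_\phi\quad\mbox{weakly}.$$
\end{lem}

\begin{proof}
(a) Put $M_i:=\psi(Y_i)$, so that $|M_i-\psi(S_i)|\le1$. No unit vector is constant on $2k-1$ of the steps. By compactness, the conditional variances of the increments of $M$ are at least $c$, uniformly in $\psi$.

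Let $\tau$ be either $\tau_\psi$ or the first time when $\psi(S_i)<0$. For $h\ge2$, put $T:=\min\{i:\psi(S_i)\ge h\}$ and $\nu:=\min\{\tau,T\}$. The martingale is bounded up to time $\nu$, so $\E_e\nu<\infty$. Also $|M_\tau|\le2$ and $|M_T-h|\le2$. Optional stopping of $M$ gives $\P_e\{T<\tau\}\le C/h$. Hence $\tau$ is finite a.s., and the same identity gives
\begin{equation}\label{ruin}
h\,\P_e\{T<\tau\}=\E_e(M_1-M_\tau)+O(1/h).
\end{equation}
Further, $c\,\E_e(\nu-1)\le\E_eM_\nu^2\le Ch$, so
\begin{equation}\label{mean time}
\E_e\nu\le Ch.
\end{equation}
Therefore $\P_e\{\tau>j\}\le C/h+Ch/j$, and it remains to take $h=2\sqrt j$.

(b) A hyperplane contains at most $Cr^{k-1}$ lattice points of norm at most $r$, for $r\ge1$. Take $r=\sqrt m\log m$. By \eqref{LLT} and Azuma's inequality, the paths of length $m$ with a prescribed increment of $\psi$ have weight at most $Cm^{-1/3}$. Now cut the path into three nearly equal parts. The first part and the reversed last part are of the kind considered in (a), and they determine the increment of $\psi$ along the middle part. This gives the bound $Cj^{-1/2}j^{-1/3}j^{-1/2}$.

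(c) Take $\tau=\tau_\psi$. Since $\phi$ is generic, for each lattice point $z$ the signs of $\psi(z)$ and $\phi(z)$ agree when $\psi$ is close to $\phi$. So a.s. $\tau_\psi=\tau_\phi$ eventually, and $\E_e(M_1-M_\tau)\to v_e$ by bounded convergence.

Fix $\delta\in(0,1)$, put $h:=\delta\sigma\sqrt j$, and consider the event
$$\Omega:=\Bigl\{\nu\le\delta^{1/2}j,\ \max_{i\le\nu}|S_i|\le\delta^{1/4}\sqrt j\Bigr\}.$$
We have $\E_e|Y_\nu|^2\le C\,\E_e\nu$. By \eqref{mean time} and the inequalities of Markov and Doob,
\begin{equation}\label{Omega}
\P_e(\Omega^c)\le C\sqrt{\delta/j}.
\end{equation}
On $\Omega$, the event $\{\tau>j\}$ implies $\{T<\tau\}$.

Condition on the walk up to time $T$, on the event $\Omega\cap\{T<\tau\}$. The remaining $j':=j-T$ steps form a walk $S'$. We have $\tau>j$ if and only if $\min\psi(\bS'_{j'})>-\delta'$, where
$$\delta':=\frac{\psi(S_T)}{\sigma\sqrt{j'}}\in\bigl[\delta,\ \delta(1-\delta^{1/2})^{-1/2}+o(1)\bigr].$$
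The function $\bS_j$ is obtained from $\bS'_{j'}$ by rescaling and attaching a short initial piece. This operation is $1$-Lipschitz. As $\delta\to0$, it tends to the identity uniformly on compact sets and uniformly in the past of the walk.

Let $F$ be a bounded Lipschitz functional. By the invariance principle and \eqref{meander}, the conditional expectation of $F(\bS_j)\mathbf 1_{\{\tau>j\}}$ equals $\delta(\mu_\phi(F)+\varepsilon)$. Here $\varepsilon\to0$ uniformly in the past if first $j\to\infty$ and $\psi\to\phi$, and then $\delta\to0$. By \eqref{ruin} and \eqref{Omega},
$$\sqrt j\;\P_e\bigl(\Omega\cap\{T<\tau\}\bigr)=\frac{v_e+o(1)}{\delta\sigma}+O(\delta^{1/2}).$$
We multiply these two expressions, use \eqref{Omega} on $\Omega^c$, and let $\delta\to0$.
\end{proof}

For a generic $\phi$, put $Z:=v^{\mathsf T}Nv$, where $v=(v_e)_{e\in\cE_+}$. Let $\kappa_\phi$ be a random mark such that
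$$\P\bigl\{\kappa_\phi=\{e,f\}\bigr\}=\frac{2v_ev_f}{Z}\qquad\mbox{for distinct }e,f\in\cE_+,$$
and $\kappa_\phi=*$ with the remaining probability. Every pair has positive probability. Put
$$\rho(\phi):=\P\{\kappa_\phi\ne*\}.$$
This function is invariant under the symmetries of the lattice, and in particular $\rho(-\phi)=\rho(\phi)$.

\begin{lem}\label{ONE MARK}
Let $\psi_n\to\phi$, where $\phi$ is generic. Then $\bS_n$ and the $\psi_n$-mark of $S_0,\dots,S_n$ converge jointly in law to $(B,\kappa_\phi)$, where $B$ and $\kappa_\phi$ are independent.
\end{lem}

\begin{proof}
Cut the path at the first and the last times when $\psi_n$ is minimal. Let $j,\ell,j'$ be the lengths of the three parts, and reverse the first part. Along each of the two outer parts, $\psi_n$ now stays strictly above its initial value. By Lemma~\ref{STRANDS}(a) and (b), a given triple $(j,\ell,j')$ has probability at most
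\begin{equation}\label{domination}
C(j+1)^{-1/2}(\ell+1)^{-4/3}(j'+1)^{-1/2}.
\end{equation}
So the triples with $\ell>\ell_0$ contribute $O(\ell_0^{-1/3})$. For large $n$, those with $\ell\le\ell_0$ and $\min\{j,j'\}\le\varepsilon n$ contribute $O(\sqrt\varepsilon)$.

Consider the remaining triples. For large $n$, the outer parts begin with steps $e,f\in\cE_+$. Also $\psi_n$ and $\phi$ have the same sign at all lattice points within distance $\ell_0$ of the origin. Hence the possible middle parts are exactly the sequences of loops of total length $\ell$ counted in $N_{ef}$. They are negligible after rescaling. The outer parts of length $j$ that begin with $e$ have weight $q^{-1}\P_e\{\tau_{\psi_n}>j\}$.

Let $F$ be a bounded Lipschitz functional. Apply Lemma~\ref{STRANDS}(c) to both outer parts and sum over $j$, using \eqref{domination} for dominated convergence. Then let $\varepsilon\to0$ and $\ell_0\to\infty$. We get
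$$\E F(\bS_n)\longrightarrow\Lambda(F)\sum_{e,f\in\cE_+}v_eN_{ef}v_f=Z\Lambda(F),$$
where
$$\Lambda(F):=\frac1{2kq\sigma^2}\int_0^1\frac{dt}{\sqrt{t(1-t)}}\iint F(\omega\oplus_t\omega')\,\mu_\phi(d\omega)\,\mu_\phi(d\omega').$$
Here $\omega\oplus_t\omega'$ starts at $0$ and consists of the reversal of $\omega$ followed by $\omega'$, brought to the durations $t$ and $1-t$ by Brownian scaling. By the invariance principle, $Z\Lambda(F)=\E F(B)$.

The mark $\{e,f\}$ corresponds to the two terms with $\ell=0$ and initial steps $(e,f)$ or $(f,e)$. Their contribution tends to $2v_ev_f\Lambda(F)=(2v_ev_f/Z)\,\E F(B)$, as required.
\end{proof}

We now pass to several directions and to cyclically reduced words with given exponent sums. All three theorems rest on the following statement.

\begin{prop}\label{MARKS}
Let $z_n\in\Z^k$ have coordinate sum of the same parity as $n$, and let $z_n/(\sigma\sqrt n)\to z\in\R^k$. Let $\psi_{n,i}\to\phi_i$ for $1\le i\le m$, where $\phi_1,\dots,\phi_m$ are distinct generic unit vectors. Conditionally on $\{S_n=z_n,\ X_n\ne-X_1\}$, the $\psi_{n,i}$-marks of the path converge jointly in law to independent marks $\kappa_{\phi_1},\dots,\kappa_{\phi_m}$.
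\end{prop}

\begin{proof}
I. The unconditioned walk. We first show that $\bS_n$ and the $m$ marks converge jointly to $B,\kappa_{\phi_1},\dots,\kappa_{\phi_m}$, all independent.

Let $t_i$ be the a.s. unique time at which $\phi_i(B)$ is minimal on $[0,1]$. Its law has no atoms. The times $t_i$ and $t_{i'}$ are a.s. distinct for $i\ne i'$. This is clear if $\phi_{i'}=-\phi_i$. Otherwise $t_i=t_{i'}$ would give a corner of the convex hull of the projection of $B$ to the plane spanned by $\phi_i$ and $\phi_{i'}$. But the convex hull of a planar Brownian path a.s. has a $C^1$ boundary, see Cranston, Hsu and March~\cite{CHM}.

Fix $K$, split the steps into $K$ nearly equal blocks, and discard the first $\lfloor n^{1/4}\rfloor$ steps of each block. The discarded steps do not affect the limit of $\bS_n$. The chain $X_i$ is stationary and mixes exponentially fast, so the shortened blocks are independent up to $o(1)$ in total variation.

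Every subsequence has a further subsequence along which the rescaled blocks and all their marks converge jointly. The limit consists of independent tuples
$$\bigl(B^{(r)},\kappa_1^{(r)},\dots,\kappa_m^{(r)}\bigr),\qquad1\le r\le K,$$
and $B$ is the concatenation of the rescaled $B^{(r)}$. By Lemma~\ref{ONE MARK}, each single $\kappa_i^{(r)}$ is independent of $B^{(r)}$ and has the law of $\kappa_{\phi_i}$.

The time $t_i$ a.s. lies in the interior of some block $r_i$, so the limit of the $i$th mark of the whole path is $\kappa_i^{(r_i)}$. The indices $r_i$ are functions of $B$. On the event that they are distinct, the conditional law of $(\kappa_i^{(r_i)})_{i\le m}$ given $B$ is therefore the required product law. The probability of this event tends to one as $K\to\infty$, which proves the claim.

II. The conditioned walk. Fix $\varepsilon\in(0,1/2)$ and put $n':=\lfloor(1-\varepsilon)n\rfloor$. By the Markov property and \eqref{LLT}, the conditional law of the first $n'$ steps has density
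$$\frac{\varepsilon^{-k/2}}{g(z)}\;g\Bigl(\frac{z-\sqrt{1-\varepsilon}\,\bS_{n'}(1)}{\sqrt\varepsilon}\Bigr)+o(1)$$
with respect to their unconditional law, where $o(1)$ is uniform. The main term is a bounded continuous functional of $\bS_{n'}$. By the independence proved in Part~I, the marks of $S_0,\dots,S_{n'}$ have the same limit law with and without the conditioning.

The same density, applied also to the reversed word, shows that the conditioned process $\bS_n$ converges to the Brownian bridge from $0$ to $z$. The $i$th mark of the whole path equals that of its first $n'$ steps unless $\psi_{n,i}$ attains its minimum at some time in $[n',n]$. The minimum of $\phi_i$ along the bridge is a.s. not attained at time $1$. So the upper limit of the probability of this exception tends to zero with $\varepsilon$.
\end{proof}

Suppose that $\psi(z_n)=0$. Then $\psi(S_1),\dots,\psi(S_n)$ has a unique minimum if and only if the $\psi$-mark differs from $*$, except when this unique minimum is at time $n$. The conditioned law is invariant under cyclic shifts of the word, so the exception has probability at most $1/n$. We ignore it below.

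\section{The probability of fibring}\label{Sec Fibring}

\begin{proof}[Proof of Theorem~\ref{FIBRES}]
Without conditioning, $C''(1/6)$ fails with exponentially small probability, see Arzhantseva and Ol'shanskii~\cite[Lemma~3]{AO}. By \eqref{LLT}, we condition on an event whose probability has order $n^{-dk/2}$. So $C''(1/6)$ still holds with probability tending to one, and it suffices to find an epimorphism as in (F2).

Let $V_n\subset\R^k$ be the orthogonal complement of the exponent sum vectors of the relators. The first $d$ of these vectors are zero. By \eqref{LLT}, the others, divided by $\sigma\sqrt n$, converge in law to independent standard Gaussian vectors. By the Skorokhod representation, we may assume that they converge a.s. Then $V_n$ converges to a subspace $V$ of dimension $d+1\ge2$, whose law is invariant under rotations.

Fix $m$. Given the exponent sums, choose $\phi_1,\dots,\phi_m$ independently and uniformly on the unit sphere of $V$. Each $\phi_j$ is uniform on the unit sphere of $\R^k$, so it is a.s. generic. Since $\dim V\ge2$, the $2m$ vectors $\pm\phi_j$ are a.s. distinct. The subspaces $V_n$ are rational, so there are unit vectors $\psi_{n,j}\in V_n$ that are proportional to integer vectors and tend to $\phi_j$.

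Call $j$ \emph{successful} if for every $i\le k-1$, both the $\psi_{n,j}$-mark and the $(-\psi_{n,j})$-mark of $R_i$ consist of one of $\pm e_i$ and one of $\pm e_k$. A successful $j$ provides the epimorphism required in (F2). Given their exponent sums, the relators are independent. Apply Proposition~\ref{MARKS} to each of them, with the $2m$ directions $\pm\psi_{n,j}$. The conditional probability that no $j$ is successful tends to $\prod_{j\le m}(1-\gamma(\phi_j))$, where $\gamma(\phi)>0$ is a product of $2(k-1)$ probabilities of prescribed marks. Therefore
$$\limsup_{n\to\infty}\P\{\mbox{the group does not fibre}\}\le\E\bigl(1-\E(\gamma(\phi_1)\mid V)\bigr)^m.$$
The right-hand side tends to zero as $m\to\infty$.
\end{proof}

From now on $k=2$.

\begin{proof}[Proof of Theorem~\ref{DENSITY}]
Let $\phi$ and $\phi'$ be generic with $\phi'\ne\pm\phi$. Proposition~\ref{MARKS}, with $z_n=0$ and the four directions $\pm\phi,\pm\phi'$, gives
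$$\P\{\phi\in\Phi(R)\}\to\rho(\phi)^2,\qquad\P\{\phi,\phi'\in\Phi(R)\}\to\rho(\phi)^2\rho(\phi')^2.$$
Integrate these relations over $I$ and $I\times I$. The mean of $|\Phi(R)\cap I|$ tends to $\int_I\rho^2\,d\phi$, and its variance tends to zero.
\end{proof}

For an unrestricted relator, we may again assume that $S_n/\sqrt n$ converges a.s. to a standard Gaussian vector. When $S_n\ne0$, the only epimorphisms $G\to\Z$ are given by the two primitive vectors orthogonal to $S_n$. Their directions converge to $\pm\phi$, where $\phi$ is uniform on the circle. By (F1) and Proposition~\ref{MARKS},
\begin{equation}\label{pn}
p_n=\int\rho(\phi)^2\,d\phi+o(1).
\end{equation}
Since $0.934^2>0.87$ and $0.96435^2<0.93$, Theorem~\ref{BOUNDS} reduces to the stated bounds for $\rho$. We prove them for every generic $\phi$.

\section{The upper bound}\label{Sec Upper}

Write $a=(1,0)$ and $b=(0,1)$. By the symmetries of the lattice, we may assume that $0<\phi(a)<\phi(b)$, so that $\cE_+=\{a,b\}$. Put
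$$L=:\begin{pmatrix}x&s\\ s&y\end{pmatrix},\qquad t:=1-s,\qquad D:=\det(I-JL)=t^2-xy,\qquad r:=\frac{v_b}{v_a}.$$
The series for $N$ converges, so the spectral radius $s+\sqrt{xy}$ of $JL$ is less than one. Hence $t>0$, $D>0$, and
\begin{equation}\label{N}
N=(I-JL)^{-1}J=\frac1D\begin{pmatrix}y&t\\ t&x\end{pmatrix}.
\end{equation}
Since $\rho=2v_av_b/(v^{\mathsf T}Nv)$, we obtain
\begin{equation}\label{rho}
\rho(\phi)=\frac{D}{\sqrt{D+xy}+\frac12(xr+y/r)}.
\end{equation}
The quantities $x,y,r$ are functions of $\phi$. The determinant $D$, however, is a constant.

\begin{lem}\label{ZETA}
For every generic $\phi$,
$$D=\frac8{27}\,e^{4\beta/\pi}=0.9510851\ldots,$$
where $\beta=\sum_{j\ge0}(-1)^j(2j+1)^{-2}$ is Catalan's constant.
\end{lem}

\begin{proof}
Let $c_n$ be the number of cyclically reduced words of length $n$ in the commutator subgroup. Let $c_{n,j}$ count those for which $\phi(S_1),\dots,\phi(S_n)$ attains its minimum exactly $j$ times. Exactly $j$ of the $n$ cyclic shifts of such a word start at a minimum. The words that start at a minimum are the cyclic concatenations of $j$ loops without backtracking. Hence $\tr(JL)^j=\sum_n\frac jn\,c_{n,j}3^{-n}$, and
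$$-\log D=\sum_{j\ge1}\frac1j\tr(JL)^j=\sum_{n\ge1}\frac{c_n}{n}\,3^{-n}.$$

The last series is the logarithm of the Ihara zeta function of $\Z^2$ at the point $1/3$, and its evaluation is standard, see \cite{Bass, Clair}. For $\theta\in[-\pi,\pi]^2$, consider the $4\times4$ matrix $\Theta_{ef}:=\mathbf 1_{\{f\ne-e\}}\exp(i\theta\cdot f)$. Then $c_n$ is the average of $\tr\Theta^n$ over $\theta$, and
$$\det(I-u\Theta)=(1-u^2)\bigl(1+3u^2-2u\cos\theta_1-2u\cos\theta_2\bigr).$$
For $0<u<1/3$, the sum $\sum_n c_nu^n/n$ is the average of $-\log\det(I-u\Theta)$. Letting $u\nearrow1/3$, we get
$$\log D=\log\frac8{27}+\frac1{4\pi^2}\iint_{[-\pi,\pi]^2}\log(4-2\cos\theta_1-2\cos\theta_2)\,d\theta.$$
The last term is the classical integral of Kasteleyn~\cite{Kast}. It equals $4\beta/\pi$, and $e^{4\beta/\pi}=3.2099123\ldots$
\end{proof}

By \eqref{rho} and the inequality of means,
\begin{equation}\label{AMGM}
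\rho\le\frac{D}{\sqrt{D+xy}+\sqrt{xy}},
\end{equation}
so we need a lower bound for $xy$. We get it by comparing $H$ with its translates.

For $A\subset\Z^2$, let $W_A(z,z')$ be the weight of the paths from $z$ to $z'$ with all vertices in $A$. The path of length zero is included when $z=z'$. Deleting the first and the last steps of a loop gives
\begin{equation}\label{W}
W_H(a,a)=1+9x,\qquad W_H(b,b)=1+9y,\qquad W_H(a,b)=9s.
\end{equation}
Put $\bar H:=H\cup\{0\}$. A path from $0$ to $0$ in $\bar H$ is a sequence of loops. With $\mathbf 1=(1,1)^{\mathsf T}$, this gives
$$W_{\bar H}(0,0)=1+\mathbf 1^{\mathsf T}(L+LJL+\cdots)\mathbf 1=\mathbf 1^{\mathsf T}N\mathbf 1-1.$$
A path from $a$ to $a$ in $\bar H$ either avoids $0$ or can be cut at its first and last visits to $0$. Hence
$$W_{\bar H}(a,a)=1+9x+w^{\mathsf T}Nw,\qquad w:=\tfrac13(1+9x,\ 9s)^{\mathsf T}.$$
Both $a+\bar H$ and $b-a+\bar H$ are contained in $H$. Therefore $W_H(a,a)\ge W_{\bar H}(0,0)$ and $W_H(b,b)\ge W_{\bar H}(a,a)$. By \eqref{N} and \eqref{W}, after dropping some nonnegative terms,
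\begin{equation}\label{two ineq}
9x\ge\frac{x+y+2t}{D}-2,\qquad 9y\ge9x+\frac{y}{9D}+\frac{2st(1+9x)}{D}.
\end{equation}

Suppose that $xy\le0.00012$. Then $\sqrt D\le t<0.9753$, so $st=t(1-t)>0.9753\cdot0.0247$. Consequently,
$$1/D>1.0514,\qquad 2t/D-2>0.05078,\qquad 2st/D>0.05065.$$
Now \eqref{two ineq} gives
$$x\ge0.132\,y+0.00638,\qquad y\ge1.064\,x+0.0057.$$
It follows that $x>0.00829$ and $y>0.0145$. Then $xy>0.00012$, a contradiction.

Thus $xy>0.00012$, and the denominator in \eqref{AMGM} exceeds $0.975297+0.010954$. We conclude that
$$\rho<\frac{0.951086}{0.98625}<0.96435.$$

\section{The lower bound}\label{Sec Lower}

We keep the notation of Section~\ref{Sec Upper} and bound the denominator in \eqref{rho} from above.

1. The ratio $r$.

For $z\in H$, let $Q_j(z)$ be the weight of the paths of length $j$ that start at $z$ and stay in $H$. By translation, $Q_j(z)$ is nondecreasing in $\phi(z)$. For $e\in\{a,b\}$ we have $Q_j(e)=\P_e\{\tau_\phi>j+1\}$, so $\sqrt j\,Q_j(e)\to\sqrt{2/\pi}\,v_e$ by Lemma~\ref{STRANDS}(c). In particular, $r\ge1$.

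The only neighbours of $a$ in $H$ are $2a$ and $a+b$. Split the paths from these two points according to whether their first step goes to $a$. For $j\ge2$, this gives
$$3Q_{j+1}(a)+\tfrac13Q_{j-1}(a)=Q_j(2a)+Q_j(a+b)\ge Q_j(a)+Q_j(b).$$
In the limit, $\frac{10}3v_a\ge v_a+v_b$. Hence
\begin{equation}\label{r}
1\le r\le7/3.
\end{equation}

2. The weights $x$ and $y$.

Let $A\subset H$ be finite, and let $\mathsf A$ and $\mathsf D$ be the adjacency and the degree matrices of the subgraph induced on $A$. The standard recursion for non-backtracking paths (see \cite{Bass}) shows that their generating matrix is $(1-u^2)(I-u\mathsf A+u^2(\mathsf D-I))^{-1}$. The series converges at $u=1/3$, since the exit time of the walk from $A$ has finite mean. At this point the formula reads
$$W_A=\tfrac83\,\Delta_A^{-1},\qquad\Delta_A:=\mathsf D-\mathsf A+\tfrac23(4I-\mathsf D).$$
The matrix $\Delta_A$ is the grounded Laplacian of an electrical network. In this network every edge inside $A$ has resistance $1$, and every lattice edge leaving $A$ is replaced by a resistance $3/2$ to the ground. So the effective resistance from $a$ to the ground is $\frac38W_A(a,a)$, and that between $a$ and $b$ is
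$$\tfrac38\bigl(W_A(a,a)+W_A(b,b)-2W_A(a,b)\bigr).$$
By Rayleigh's monotonicity principle \cite[Ch.~2]{LP}, we may bound both from above using a subnetwork. Write $\alpha\parallel\alpha':=\alpha\alpha'/(\alpha+\alpha')$, and let $A$ contain all points of $H$ within distance $5$ of the origin. We use three edge-disjoint pieces.

The first piece is the path $a,a+b,b$. It has resistance $2$.

The second piece consists of the edge from $a$ to $(2,0)$, the edge from $(2,0)$ to $(2,-1)$, and the path $(2,0),(3,0),(3,-1),(3,-2)$. No point $(i,-i)$ with $i\ge0$ lies in $H$. So each of $a$, $(2,-1)$ and $(3,-2)$ has two resistors to the ground, which we include. This piece joins $a$ to the ground with resistance
$$\tfrac34\parallel\bigl(1+(\tfrac74\parallel\tfrac{15}4)\bigr)=\tfrac{579}{1036}<0.56.$$

The third piece is the path $b,(-1,1),(-2,1)$, with one resistor to the ground at each of its three vertices. It joins $b$ to the ground with resistance
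$$\tfrac32\parallel\bigl(1+(\tfrac32\parallel\tfrac52)\bigr)=\tfrac{93}{110}<0.85.$$

Some of the points $(2,-1)$, $(3,-1)$, $(3,-2)$, $(-2,1)$ may lie outside $H$. In that case the edge leaving $H$ and the branch beyond it, whose total resistance is at least $7/4$, are replaced by a resistance $3/2$ to the ground. The two bounds remain valid.

Letting $A\nearrow H$ and using \eqref{W}, we find that
$$\tfrac38(1+9x)\le0.56\parallel2.85<0.4681,\qquad \tfrac38(2+9x+9y-18s)\le2\parallel1.41<0.827.$$
Since $s\le1-\sqrt D<0.02477$, these inequalities give
$$x<0.0276,\qquad x+y<0.0724.$$

3. Conclusion.

The function $r\mapsto xr+y/r$ is convex, so by \eqref{r},
$$xr+y/r\le\max\bigl\{x+y,\ \tfrac{40}{21}x+\tfrac37(x+y)\bigr\}<0.0836.$$
Also $xy<0.0362^2$, and hence $\sqrt{D+xy}<0.976$. By \eqref{rho},
$$\rho>\frac{0.95108}{0.976+0.0418}>0.934.$$
Together with Section~\ref{Sec Upper} and \eqref{pn}, this proves Theorem~\ref{BOUNDS}. \qed

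\section{Concluding remarks and open questions}\label{Sec Concluding}

1. The rate of convergence in Theorem~\ref{FIBRES}.

Our proof fixes the number of directions before letting $n\to\infty$, so it gives no rate. The convex hull of a planar random walk typically has about $2\log n$ vertices. This suggests that $1-p_n^0$ decays as a power of $n$, but we have not proved it.

2. The exact value of $\int\rho^2\,d\phi$.

Of the quantities in \eqref{rho}, we know only $D$ in closed form. Our bounds for $x$, $y$ and $r$ do not use the direction, and the network in Section~\ref{Sec Lower} is very small, so both estimates can be improved. We do not know whether the integral has a closed form. We also do not know why the experiments reported in \cite{DT} gave a value above $0.93$.

\end{document}
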